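\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\sD}{\mathscr D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Non-local operators with arbitrary symmetric L\'evy measures]{Non-local operators with arbitrary symmetric L\'evy measures: maximal regularity and martingale problem}
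\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator
\[
\cL u(x)=\frac12\int_{\R^d}\big(u(x+z)+u(x-z)-2u(x)\big)\,a(x,z)\,\nu(\mathrm dz)
\]
for an arbitrary symmetric L\'evy measure $\nu$, without assuming scaling, absolute continuity or non-degeneracy. The coefficient $a$ is even in $z$, lies between two positive constants, and has modulus of continuity $O(\log^{-\theta}(1/r))$ in $x$. We prove that the martingale problem is well-posed if $\theta>3/2$, and in particular for all H\"older coefficients. For $\theta>1/2$ we prove maximal $L^p$-regularity, $2\le p<\infty$, and uniqueness from almost every starting point. Uniqueness then holds from every point if the symbol of $\nu$ grows at least like some positive power. The exponent $1/2$ is sharp: below it, uniqueness can fail from almost every starting point.
\end{abstract}

\maketitle
\tableofcontents

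\section{Introduction}

Much of the theory of jump processes in non-divergence form concerns stable-like operators. For these, the intensity of jumps from $x$ to $x+z$ is $a(x,z)|z|^{-d-\alpha}$, where $0<\alpha<2$ and $a$ lies between two positive constants. Their martingale problem was solved under various continuity conditions on $a$ by Komatsu \cite{Ko}, Bass--Tang \cite{BT} and Mikulevi\v cius--Pragarauskas \cite{MP}, and under a Dini condition by Jin \cite{Jin}. Maximal $L^p$-regularity was proved for H\"older coefficients in \cite{MP,DJK1} and for Dini coefficients by Ryu \cite{Ryu}. Recently Dong--Jung--Kim \cite{DJK2} showed that the square-Dini condition is the sharp one for the $L^p$-estimates. For the moduli $\log^{-\theta}(1/r)$, their threshold is $\theta=1/2$.

A second line of work replaces $|z|^{-d-\alpha}\mathrm dz$ by other L\'evy measures. Singular measures of stable type are treated in \cite{CZ,KKS}, and kernels with weak scaling properties in \cite{GS,CKP}. Following Kassmann--Mimica \cite{KM}, Hu--Zhao \cite{HZ} considered kernels of order zero, such as $|z|^{-d}\mathbf 1_{B_1}$. They proved Schauder estimates and well-posedness for the jump kernels of subordinate Brownian motions with slowly varying exponent. The pseudo-differential approach of Jacob \cite{Ja} and Hoh \cite{Hoh} admits a general reference symbol bounded below by a power, but needs a number of derivatives in $x$ that grows with the dimension. These results rely on smoothing properties of the reference process, which are established separately for each class of measures.

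In this paper the reference measure is \emph{any} symmetric measure $\nu$ on $\R^d\setminus\{0\}$ with $\int(1\wedge|z|^2)\,\nu(\mathrm dz)<\infty$. The operator and the reference symbol are
\begin{equation}\label{eq:L}
\begin{aligned}
\cL u(x)&=\frac12\int\big(u(x+z)+u(x-z)-2u(x)\big)\,a(x,z)\,\nu(\mathrm dz),\\
\psi(\xi)&=\int(1-\cos\xi\cdot z)\,\nu(\mathrm dz).
\end{aligned}
\end{equation}
The L\'evy process with exponent $\psi$ may have infinite variation and yet possess no transition density. The two questions that guide \cite{HZ} still make sense.
\begin{enumerate}[({\bf Q}$_1$)]
\item Does the solution of $\lambda u-\cL u=f$ have the full regularity measured by $\psi$?
\item Does $\cL$ determine a unique Markov process, under a continuity condition on $a$ that does not refer to $\nu$?
\end{enumerate}
We answer both affirmatively, with a power of the logarithm as modulus of continuity. To our knowledge, the results are new even for H\"older coefficients.

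\subsection{Main results and examples}
Put
\[
\omega(r)=\sup\{|a(x,z)-a(y,z)|:\ |x-y|\le r,\ z\in\R^d\}.
\]

\begin{assumption}
The function $a$ is Borel measurable and even in $z$. We use the following conditions.
\begin{enumerate}
\item[$\bf(A_1)$] $c_0\le a\le c_0^{-1}$ for some $c_0\in(0,1)$.
\item[$\bf(A_2)$] $\displaystyle\int_0^{1/2}\frac{\omega(r)}{r\sqrt{\log(1/r)}}\dd r<\infty$.
\end{enumerate}
\end{assumption}

Condition $\bf(A_2)$ is weaker than the Dini condition. It holds if $\omega(r)=O(\log^{-\theta}(1/r))$ with $\theta>1/2$.

Let $L$ be the operator in \eqref{eq:L} with $a\equiv1$. Let $H^\psi_p$ be its domain as a generator in $L^p(\R^d)$, with norm $\|u\|_p+\|Lu\|_p$.

\begin{theorem}[Maximal regularity]\label{thm:Lp}
Assume $\bf(A_1)$ and $\bf(A_2)$, and let $2\le p<\infty$. There is $\lambda_0\ge1$ such that, for every $\lambda\ge\lambda_0$, the operator $\lambda-\cL$ is an isomorphism from $H^\psi_p$ onto $L^p$, and
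\begin{equation}\label{eq:Lp}
\lambda\|u\|_p+\|Lu\|_p\le C\|\lambda u-\cL u\|_p,\qquad u\in H_p^\psi .
\end{equation}
The constant $C$ depends only on $p$ and $c_0$. The number $\lambda_0$ depends also on $d$, $\omega$ and $\int(1\wedge|z|^2)\,\nu(\mathrm dz)$.
\end{theorem}

\begin{corollary}\label{cor:holder}
Assume $\bf(A_1)$ and $\omega(r)=O(r^\beta)$, and let $0<\beta'<\beta<1$. For all large $\lambda$ and every compactly supported $f\in C^\beta$, the equation $\lambda u-\cL u=f$ has a solution with $u,Lu\in C^{\beta'}$.
\end{corollary}

A probability measure $\PP$ on the Skorokhod space $\mathbb D([0,\infty);\R^d)$, with canonical process $X$, \emph{solves the martingale problem} $(\cL,\pi)$ if $X_0$ has law $\pi$ and
\[
\varphi(X_t)-\int_0^t\cL\varphi(X_s)\dd s
\]
is a martingale for every $\varphi\in C_c^\infty$. By approximation, this then holds for every $\varphi\in C_b^2$. The problem is \emph{well-posed} if it has exactly one solution for each $\pi$. Our main result is the following.

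\begin{theorem}[Martingale problem]\label{thm:MP}
Let $\nu$ be any symmetric L\'evy measure, and assume $\bf(A_1)$.
\begin{enumerate}[(a)]
\item If $\omega(r)=o(\log^{-3/2}(1/r))$ as $r\to0$, the martingale problem for $\cL$ is well-posed.
\item If $\bf(A_2)$ holds, then $(\cL,\delta_x)$ has a solution for every $x$, and the solution is unique for Lebesgue almost every $x$.
\item Suppose that $\bf(A_2)$ holds and that $\liminf_{|\xi|\to\infty}|\xi|^{-\alpha}\psi(\xi)>0$ for some $\alpha>0$. Then the martingale problem is well-posed. Moreover, if $2\le p<\infty$, $p>d/\alpha$ and $\lambda\ge\lambda_0$, then
\begin{equation}\label{eq:krylov}
\sup_x\E_x\int_0^\infty e^{-\lambda t}|f(X_t)|\dd t\le C\|f\|_p .
\end{equation}
\end{enumerate}
In cases (a) and (c), the solutions form a strong Markov process with a Feller semigroup on $C_0(\R^d)$.
\end{theorem}

The exponent $1/2$ in part (b) cannot be lowered.

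\begin{theorem}[Non-uniqueness]\label{thm:non}
Let $d=1$ and $\nu=\sum_{k\ge1}(\delta_{4^{-k}}+\delta_{-4^{-k}})$. For every $\theta\in(0,1/2)$ there is an even coefficient with $1/2\le a\le3/2$ and $\omega(r)=O(\log^{-\theta}(1/r))$ such that $(\cL,\delta_x)$ has more than one solution for almost every $x$.
\end{theorem}

The coefficient may also be allowed to vanish, provided that the symbol remains elliptic.

\begin{theorem}\label{thm:deg}
Replace $\bf(A_1)$ by the conditions $0\le a\le c_0^{-1}$ and
\begin{equation}\label{eq:ell}
1+\int(1-\cos\xi\cdot z)\,a(x,z)\,\nu(\mathrm dz)\ge c_0\psi(\xi),\qquad x,\xi\in\R^d .
\end{equation}
Then Theorem \ref{thm:Lp} with $p=2$ and Theorem \ref{thm:MP}(b) remain true. The martingale problem is well-posed if $\omega(r)=o(\log^{-5/2}(1/r))$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item We do not know whether $\bf(A_2)$ gives uniqueness from every point for every $\nu$. Thus the optimal exponent in Theorem \ref{thm:MP}(a) is only known to lie in $[1/2,3/2]$.
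\item Evenness cannot be dropped. Take $\nu=\delta_{1/2}+\delta_{-1/2}$ and the usual compensated operator. Its drift $\frac12(a(x,-\frac12)-a(x,\frac12))$ can equal $|x|^\beta\wedge1$ with $0<\beta<1$. Peano's example then gives several solutions from $0$.
\item More is true for special measures. Hu--Zhao \cite{HZ} allow coefficients that are not even, and for the kernel $|z|^{-d}\mathbf 1_{B_1}$ they allow every $\theta>0$. The measure in Theorem \ref{thm:non} has the same tail $\nu(B_r^c)\asymp\log(1/r)$, so their theorem depends on more than the order of the kernel. For the stable kernel, the square-Dini condition of \cite{DJK2} is slightly weaker than $\bf(A_2)$. The counterexample given there shows that $\theta>1/2$ is also the optimal range in Theorem \ref{thm:Lp}.
\end{enumerate}
\end{remark}

\begin{example}
Theorem \ref{thm:MP}(a) covers every even L\'evy density. This includes the jump kernels of all subordinate Brownian motions, the kernel $|z|^{-d-2}\log^{-2}(2/|z|)\mathbf 1_{B_1}$ of order two, and kernels whose order oscillates between $0$ and $2$.
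\end{example}

\begin{example}
Let $\psi(\xi)=\sum_i|\xi_i|^{\alpha_i}$ with $\alpha_i\in(0,2)$. Part (c) applies with no relation between $\omega$ and the indices. If some of the terms are replaced by $\log(1+\xi_i^2)$, part (a) still applies.
\end{example}

\begin{example}
Let $n_k=2^{k!}$ and $\nu=\sum_kn_k^\alpha(\delta_{1/n_k}+\delta_{-1/n_k})$ with $1<\alpha<2$. The L\'evy process has infinite variation, while $\psi(2\pi n_k)\to0$. Hence neither its semigroup nor its resolvent has a density. Nevertheless, every H\"older coefficient satisfying $\bf(A_1)$ determines a unique Feller process.
\end{example}

\subsection{Approach}
Heat kernel bounds, Sobolev embeddings and Krylov--Safonov estimates all fail in this generality. Two other tools take their place.

The first is a maximal inequality. Ba\~nuelos--Bogdan \cite{BB} used martingale transforms to show that, if $a$ does not depend on $x$, then $\|\cL u\|_p\le C\|Lu\|_p$ for every symmetric $\nu$. We apply their representation to $N$ such operators at once and find that the maximum costs only a factor $\sqrt{\log N}$. The same growth is known for Mikhlin--H\"ormander multipliers \cite{GHS}. As in \cite{MP}, a variable coefficient is handled by taking a supremum over the point at which it is frozen. We estimate this supremum by Dudley's chaining \cite{Du}, which produces $\bf(A_2)$.

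The second tool passes from $L^2$ to a single starting point. We mollify the Green measure of an arbitrary solution at scale $r$. As in Figalli's treatment of Fokker--Planck equations \cite{Fi}, the result solves an equation with a perturbed coefficient $a+b$. The perturbation is only logarithmically small, whereas the mollified initial law has $L^2$-norm of order $r^{-d/2}$. We therefore consider the coefficients $a+\zeta b$ with complex $\zeta$. The $L^2$-theory makes the resolvent holomorphic in a large disc, and the maximum principle bounds it on the real diameter. A Bernstein-type inequality then reduces the loss $r^{-d/2}$ to $\log(1/r)$. This step resembles Stein's proof of analyticity of symmetric Markov semigroups \cite{St}, with the coefficient in the role of time.

\smallskip
\noindent{\bf Organization.} Section \ref{sec:pre} collects four auxiliary lemmas. Theorem \ref{thm:Lp} and Corollary \ref{cor:holder} are proved in Section \ref{sec:poisson}, Theorems \ref{thm:MP} and \ref{thm:deg} in Section \ref{sec:MP}, and Theorem \ref{thm:non} in Section \ref{sec:non}.

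\smallskip
\noindent{\bf Notations.} We write
\[
\tau_zu=u(\cdot+z),\qquad \nabla_z=\tau_z-I,\qquad \Delta_z=\tau_z+\tau_{-z}-2I,
\]
and $D$ for the gradient. A \emph{coefficient} is a bounded real Borel function $b(x,z)$ that is even in $z$. Its modulus of continuity $\omega_b$ is defined like $\omega$. We put
\[
L_bu(x)=\frac12\int\Delta_zu(x)\,b(x,z)\,\nu(\mathrm dz),\qquad b^y(z)=b(y,z).
\]
With $r_k=\exp(-2^k)$ for $k\ge0$, set
\[
\Omega_k(b)=\sum_{j\ge k}2^{j/2}\omega_b(r_j),\qquad \|b\|_*=\|b\|_\infty+\Omega_0(b).
\]
Since $\omega$ is monotone, $\bf(A_2)$ is equivalent to $\Omega_0(a)<\infty$. We fix an even probability density $\eta\in C_c^\infty(B_1)$ and put $\eta_r=r^{-d}\eta(\cdot/r)$. Finally, $\ip fg=\int fg\dd x$.

\section{Preliminaries}\label{sec:pre}

\subsection{The reference semigroup}
Let $Z$ be the L\'evy process with exponent $\psi$, and let $P_tf(x)=\E f(x+Z_t)$. Taylor's formula gives
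\begin{equation}\label{eq:W2}
\|L_bu\|_p\le C\|b\|_\infty\|u\|_{W^{2,p}},\qquad 1\le p\le\infty .
\end{equation}
Let $\sD=\bigcap_mW^{m,1}(\R^d)$. Its elements are smooth with bounded derivatives. The space $\sD$ is invariant under $L$ and $P_t$ and dense in $L^p$ for $p<\infty$. It is therefore dense in $H_p^\psi$. Put
\[
\Gamma(u)=L(u^2)-2uLu=\int(\nabla_zu)^2\,\nu(\mathrm dz).
\]

\begin{lemma}\label{lem:gamma}
For $p\ge2$, $\lambda>0$ and $u\in\sD$,
\[
\|\Gamma(u)^{1/2}\|_p\le 2\lambda^{-1/2}\big(\lambda\|u\|_p+\|Lu\|_p\big).
\]
\end{lemma}

\begin{proof}
Let $f=\lambda u-Lu$. Since $P_s$ commutes with $\nabla_z$, Jensen's inequality gives
\[
P_t(f^2)-(P_tf)^2=\int_0^tP_s\Gamma(P_{t-s}f)\dd s\ge t\,\Gamma(P_tf).
\]
As $P_t$ is a contraction of $L^{p/2}$, we get $\|\Gamma(P_tf)^{1/2}\|_p\le t^{-1/2}\|f\|_p$. Now apply Minkowski's inequality to $u=\int_0^\infty e^{-\lambda t}P_tf\dd t$.
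\end{proof}

\subsection{A martingale inequality}
The next lemma is a form of the well-known $2$-smoothness of $\ell^q$; compare \cite{Pi}.

\begin{lemma}\label{lem:mart}
Let $2\le p<\infty$, and let $F,M^1,\dots,M^N$ be purely discontinuous $L^p$-martingales on $[0,T]$. Suppose that $M^i_0=0$ and $|M^i_t-M^i_{t-}|\le|F_t-F_{t-}|$ for all $i,t$. Then
\[
\E\max_i|M_T^i|^p\le C_p(\log 2N)^{p/2}\,\E|F_T|^p .
\]
\end{lemma}

\begin{proof}
Let $q=2+\log N$, so that $|y|_\infty\le|y|_q\le e|y|_\infty$ on $\R^N$. Differentiation and H\"older's inequality show that $G(y)=|y|_q^p$ satisfies
\[
D^2G(y)(h,h)\le p(p+q)\,|y|_q^{p-2}|h|_q^2,\qquad y\ne0 .
\]
Put $M=(M^1,\dots,M^N)$ and $M^*=\sup_{t\le T}|M_t|_q$. On the segment from $M_{t-}$ to $M_t$ the norm is at most $M^*$. It\^o's formula, localization and Taylor's formula therefore give
\[
\E|M_T|_q^p\le\frac{p(p+q)}2\,\E\Big[(M^*)^{p-2}\sum_{t\le T}|M_t-M_{t-}|_q^2\Big]\le C_p\,q\,\E\big[(M^*)^{p-2}[F]_T\big].
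\]
To avoid the origin in this computation, append to $M$ a constant coordinate $\eps$ and let $\eps\to0$. By the inequalities of Doob and H\"older, $\E(M^*)^p\le C_pq^{p/2}\,\E[F]_T^{p/2}$. Burkholder's inequality completes the proof.
\end{proof}

\subsection{A Bernstein-type inequality}
We use the following classical consequence of the two-constants theorem.

\begin{lemma}\label{lem:bern}
Let $\varrho\ge2$ and $N\ge1$. Let $\Phi$ be holomorphic near the disc $|\zeta|\le\varrho$, with $|\Phi|\le e^N$ on the disc and $|\Phi|\le1$ on $[-\varrho,\varrho]$. Then $|\Phi(1)-\Phi(0)|\le CN/\varrho$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The bounded harmonic function $h(\zeta)=\frac2\pi\arg\frac{\varrho+\zeta}{\varrho-\zeta}$ vanishes on the real diameter and equals $\pm1$ on the two half circles. The maximum principle in each half disc gives $\log|\Phi|\le N|h|$. For $|\zeta|\le3\varrho/4$ we have $|h(\zeta)|\le C|\operatorname{Im}\zeta|/\varrho$. Hence $|\Phi|\le C$ on the disc of radius $\varrho/(4N)$ around any $t\in[0,1]$. Cauchy's estimate gives $|\Phi'(t)|\le CN/\varrho$.
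\end{proof}

\subsection{Existence and compactness}

\begin{lemma}\label{lem:exist}
Let $b_n,b\ge0$ be coefficients that are continuous in $x$, with $b_n\to b$ uniformly. The problem $(L_b,\pi)$ has a solution for every $\pi$. If $x_n\to x$ and $\PP_n$ solves $(L_{b_n},\delta_{x_n})$, then $(\PP_n)$ is relatively compact, and each limit point solves $(L_b,\delta_x)$.
\end{lemma}

\begin{proof}
The jump kernel is continuous in $x$, symmetric, and dominated by $\|b\|_\infty\nu$. Existence is therefore classical; see \cite{Str} or \cite[Section IX.2]{JS}. Test a solution with a bump function of width $R$ after a bounded stopping time $T$. This gives
\begin{equation}\label{eq:exit}
\PP\Big(\sup_{s\le t}|X_{T+s}-X_T|>R\Big)\le C\|b\|_\infty\,t\int\big(1\wedge|z/R|^2\big)\,\nu(\mathrm dz).
\end{equation}
The right side tends to zero as $t\to0$ and as $R\to\infty$, so Aldous's criterion applies. Since $L_{b_n}\varphi\to L_b\varphi\in C_b$ uniformly, limit points are solutions \cite[Lemma 4.5.1]{EK}.
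\end{proof}

\section{Poisson equations}\label{sec:poisson}

Throughout this section $2\le p<\infty$.

\subsection{Spatially homogeneous coefficients}

\begin{proposition}\label{prop:max}
Let $b_1,\dots,b_N$ be coefficients that do not depend on $x$, with $|b_i|\le1$. Then
\[
\Big\|\max_{i\le N}|L_{b_i}u|\Big\|_p\le C_p\sqrt{\log2N}\,\|Lu\|_p,\qquad u\in\sD,
\]
where $C_p$ depends only on $p$.
\end{proposition}

\begin{proof}
Let $\widetilde{\mathcal N}$ be the compensated jump measure of $Z$. Put $f=Lu$, and fix $T>0$ and $x\in\R^d$. By It\^o's formula,
\[
F^x_t:=P_{T-t}f(x+Z_t)=P_Tf(x)+\int_0^t\!\!\int\nabla_zP_{T-s}f(x+Z_{s-})\,\widetilde{\mathcal N}(\mathrm ds,\mathrm dz).
\]
Following \cite{BB}, define
\[
M^{x,i}_t=\int_0^t\!\!\int b_i(z)\,\nabla_zP_{T-s}f(x+Z_{s-})\,\widetilde{\mathcal N}(\mathrm ds,\mathrm dz).
\]
These martingales have bounded jumps and bounded predictable brackets, so all their moments are finite. Apply Lemma \ref{lem:mart} and integrate in $x$ to obtain
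\begin{equation}\label{eq:M}
\int\E\max_i|M^{x,i}_T|^p\dd x\le C_p(\log2N)^{p/2}\|f\|_p^p .
\end{equation}

Let $g_1,\dots,g_N\in C_c^\infty$. The variable $g_i(x+Z_T)$ has a representation of the same form as $F^x_T$. We use the It\^o isometry, the translation invariance of Lebesgue measure, and the identity $\ip{\nabla_zv}{\nabla_zw}=-\ip{\Delta_zv}w$. They give
\begin{align*}
\int\E\big[M_T^{x,i}g_i(x+Z_T)\big]\dd x
&=\int_0^T\!\!\int b_i(z)\ip{\nabla_zP_tf}{\nabla_zP_tg_i}\,\nu(\mathrm dz)\dd t\\
&=-2\int_0^T\ip{L_{b_i}P_{2t}Lu}{g_i}\dd t
=\ip{L_{b_i}(u-P_{2T}u)}{g_i}.
\end{align*}
The symbol of $L_{b_i}P_{2T}$ is bounded by $\psi e^{-2T\psi}\le1/T$, so $L_{b_i}P_{2T}u\to0$ in $L^2$ as $T\to\infty$. Sum over $i$, apply H\"older's inequality and \eqref{eq:M}, and let $T\to\infty$. This yields
\[
\Big|\sum_i\ip{L_{b_i}u}{g_i}\Big|\le C_p\sqrt{\log2N}\,\|Lu\|_p\,\Big\|\sum_i|g_i|\Big\|_{p/(p-1)} .
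\]
The assertion follows by duality.
\end{proof}

Assume $\bf(A_1)$ and fix $y$. Apply the proposition with $N=1$, the L\'evy measure $a^y\nu$ and the coefficient $c_0/a^y$. It gives $\|Lv\|_p\le C\|L_{a^y}v\|_p$. Since $L_{a^y}$ generates a contraction semigroup, we also have $\lambda\|v\|_p\le\|\lambda v-L_{a^y}v\|_p$. Hence
\begin{equation}\label{eq:const}
\lambda\|v\|_p+\|Lv\|_p\le C(p,c_0)\|\lambda v-L_{a^y}v\|_p,\qquad v\in\sD,\ \lambda\ge1 .
\end{equation}

\subsection{Spatially inhomogeneous coefficients}

\begin{lemma}\label{lem:chain}
If $\|b\|_*<\infty$, then for all $y\in\R^d$, $k\ge0$ and $v\in\sD$,
\[
\Big\|\sup_{|y'-y|\le r_k}|L_{b^{y'}}v-L_{b^y}v|\Big\|_p\le C(d,p)\,\Omega_k(b)\,\|Lv\|_p .
\]
\end{lemma}

\begin{proof}
Let $T_k=\{y\}$. For $j>k$, let $T_j$ be a maximal $r_j$-separated subset of $\overline B_{r_k}(y)$. Then $\log(2|T_{j+1}|)\le C_d2^j$, and each $y'\in T_{j+1}$ has a parent $\sigma_j(y')\in T_j$ at distance at most $r_j$.

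The set $\bigcup_jT_j$ is dense in the ball, and $y'\mapsto L_{b^{y'}}v(x)$ is continuous by \eqref{eq:W2}. Following the chain of parents, we bound the supremum by
\[
\sum_{j\ge k}\ \max_{y'\in T_{j+1}}\big|L_{b^{y'}-b^{\sigma_j(y')}}v\big| .
\]
By Proposition \ref{prop:max}, the $j$th term has $L^p$-norm at most $C2^{j/2}\omega_b(r_j)\|Lv\|_p$.
\end{proof}

We next localize. Given $k$, choose $\chi\in C_c^\infty(B_{r_k})$ with $\|\chi\|_p=1$, and put $\chi_y=\chi(\cdot-y)$. The product rule
\[
\Delta_z(\chi u)=\chi\Delta_zu+u\Delta_z\chi+\nabla_z\chi\,\nabla_zu+\nabla_{-z}\chi\,\nabla_{-z}u
\]
shows that, for every coefficient $b$ and every $u\in\sD$,
\begin{equation}\label{eq:comm}
|L_b(\chi_yu)-\chi_yL_bu|\le\|b\|_\infty E_y,\qquad E_y:=\int\big(|u||\Delta_z\chi_y|+|\nabla_zu||\nabla_z\chi_y|\big)\,\nu(\mathrm dz).
\end{equation}
We have $\|\Delta_z\chi\|_p\le C_k(1\wedge|z|^2)$ and $\|\nabla_z\chi\|_p\le C_k(1\wedge|z|)$. Minkowski's inequality in $y$ and the Cauchy--Schwarz inequality in $z$ give
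\[
\|E_y(x)\|_{L^p(\mathrm dy)}\le C_k\big(|u(x)|+\Gamma(u)(x)^{1/2}\big).
\]
By Lemma \ref{lem:gamma}, it follows that
\begin{equation}\label{eq:E}
\Big(\int\|E_y\|_p^p\dd y\Big)^{1/p}\le C_k\lambda^{-1/2}\big(\lambda\|u\|_p+\|Lu\|_p\big),\qquad\lambda\ge1 .
\end{equation}
Here $C_k$ depends on $k$, $d$, $p$ and $\int(1\wedge|z|^2)\,\nu(\mathrm dz)$.

\begin{proposition}\label{prop:bdd}
If $\|b\|_*<\infty$, then $L_b$ extends from $\sD$ to a bounded operator $H_p^\psi\to L^p$ of norm at most $C\|b\|_*$, where $C$ does not depend on $b$.
\end{proposition}

\begin{proof}
Take $k=0$ and $v=\chi_yu$. Since $\chi_y$ vanishes outside $B_{r_0}(y)$, \eqref{eq:comm} gives
\[
|\chi_yL_bu|\le\sup_{|y'-y|\le r_0}|L_{b^{y'}}v|+\|b\|_\infty E_y .
\]
By Proposition \ref{prop:max} and Lemma \ref{lem:chain}, the supremum has norm at most $C\|b\|_*\|Lv\|_p$. Also $\|Lv\|_p\le\|\chi_yLu\|_p+\|E_y\|_p$. Take the $L^p$-norm in $y$ and use \eqref{eq:E} with $\lambda=1$.
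\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
Let $u\in\sD$, $f=\lambda u-\cL u$ and $v=\chi_yu$. We claim that
\[
|\lambda v-L_{a^y}v|\le|\chi_yf|+c_0^{-1}E_y+\sup_{|y'-y|\le r_k}|L_{a^{y'}}v-L_{a^y}v| .
\]
Inside $B_{r_k}(y)$, this follows from $\cL v(x)=L_{a^x}v(x)$ and \eqref{eq:comm} with $b=a$. Outside that ball, it follows from \eqref{eq:comm} with $b=a^y$. Hence \eqref{eq:const} and Lemma \ref{lem:chain} give
\[
\lambda\|v\|_p+\|Lv\|_p\le C\big(\|\chi_yf\|_p+\|E_y\|_p\big)+C'\Omega_k(a)\|Lv\|_p ,
\]
where $C=C(p,c_0)$ and $C'=C'(d,p,c_0)$.

Fix $k$ with $C'\Omega_k(a)\le1/2$ and absorb the last term. Use $\|\chi_yLu\|_p\le\|Lv\|_p+\|E_y\|_p$, take the $L^p$-norm in $y$, and apply \eqref{eq:E}. We obtain
\[
\lambda\|u\|_p+\|Lu\|_p\le C\|f\|_p+CC_k\lambda^{-1/2}\big(\lambda\|u\|_p+\|Lu\|_p\big).
\]
For large $\lambda$ this is \eqref{eq:Lp}. It extends to $H_p^\psi$ by density and Proposition \ref{prop:bdd}. The estimate holds with the same constants for all coefficients $1-t+ta$, $0\le t\le1$. Since $\lambda-L$ is onto, the method of continuity shows that $\lambda-\cL$ is onto.
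\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:holder}]
Choose $\gamma\in(\beta',\beta)$ and $p\ge2$ with $\gamma-d/p>\beta'$. Let $u\in H_p^\psi$ be the solution given by Theorem \ref{thm:Lp}. With differences of $a$ taken in $x$,
\[
(\lambda-\cL)\nabla_hu=\nabla_hf+L_{\nabla_ha}\tau_hu .
\]
For $|h|\le1$ we have $\omega_{\nabla_ha}(r)\le C(|h|\wedge r)^\beta\le C|h|^\gamma r^{\beta-\gamma}$, so $\|\nabla_ha\|_*\le C|h|^\gamma$. Thus $\|\nabla_hu\|_p+\|\nabla_hLu\|_p\le C|h|^\gamma$. The embedding $B^\gamma_{p,\infty}\subset C^{\beta'}$ finishes the proof.
\end{proof}

Functions in $H_2^\psi$ need not be continuous, so the maximum principle requires an argument.

\begin{lemma}\label{lem:maxp}
Let $b\ge0$, $\|b\|_*<\infty$ and $\lambda>0$. Suppose that $\lambda-L_b:H_2^\psi\to L^2$ is invertible. Then $\lambda\|(\lambda-L_b)^{-1}f\|_\infty\le\|f\|_\infty$ for all real $f\in C_c^\infty$.
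\end{lemma}

\begin{proof}
Let $b_s=\eta_s*b$, with convolution in $x$. We have $\|b_s-b\|_\infty\le\omega_b(s)$ and $\omega_{b_s-b}(r)\le2\omega_b(r\wedge s)$. By dominated convergence, $\|b_s-b\|_*\to0$ as $s\to0$. By Proposition \ref{prop:bdd}, the operators $\lambda-L_{b_s}$ are invertible for small $s$, and their inverses converge in norm. We may therefore assume that all $x$-derivatives of $b$ are bounded.

In that case $h\mapsto\tau_hb$ is $C^\infty$ for the norm $\|\cdot\|_*$. If $u=(\lambda-L_b)^{-1}f$, then
\[
h\mapsto\tau_hu=(\lambda-L_{\tau_hb})^{-1}\tau_hf
\]
is a $C^\infty$ map into $L^2$. Hence $u\in W^{m,2}$ for every $m$, so $u$ is smooth and vanishes at infinity. By \eqref{eq:W2}, $L_bu$ is given by the integral formula, and the equation holds at every point. Evaluate it at a positive maximum and at a negative minimum of $u$.
\end{proof}

\section{Martingale problem}\label{sec:MP}

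In this section $\bf(A_2)$ holds; note that it follows from the hypothesis of Theorem \ref{thm:MP}(a). Existence is covered by Lemma \ref{lem:exist}. Put
\[
\eps_k=\Omega_k(a)+r_k ,
\]
so that $\eps_k\to0$.

Let $\PP$ be any solution of $(\cL,\pi)$, and let $\lambda\ge1$. Its Green measure
\[
\mu(f)=\E\int_0^\infty e^{-\lambda t}f(X_t)\dd t
\]
has mass $1/\lambda$ and satisfies
\begin{equation}\label{eq:green}
\mu(\lambda\varphi-\cL\varphi)=\pi(\varphi),\qquad\varphi\in C_b^2 .
\end{equation}
It may be singular, so we work with $\mu_r=\eta_r*\mu$ and $\pi_r=\eta_r*\pi$. We also use the positive function $w=e^{-|\cdot|}*\mu$, which satisfies $|Dw|\le w$ and $\|w\|_1+\|w\|_\infty\le C_d$.

\begin{lemma}\label{lem:moll}
Suppose $0\le a\le c_0^{-1}$, and let $r=r_k$. There is a coefficient $b$ with
\begin{equation}\label{eq:b}
a+b\ge0,\qquad\|b\|_\infty\le\eps_k,\qquad\|b\|_*\le C(d,c_0)\,\eps_k,
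\end{equation}
such that, for $2\le p<\infty$ and all $\varphi\in H_p^\psi$,
\begin{equation}\label{eq:moll}
\ip{\mu_r}{(\lambda-\cL-L_b)\varphi}=\ip{\pi_r}\varphi+r\ip w{L_b\varphi}.
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
A(x,z)=\int\eta_r(x-y)\,a(y,z)\,\mu(\mathrm dy),\qquad m=\mu_r+rw,\qquad b=\frac Am-\frac{\mu_r}m\,a .
\]
Since $A\ge0$ and $\mu_r\le m$, we have $a+b\ge0$. Since $|A-a\mu_r|\le\omega(r)\mu_r$, we have $|b|\le\omega(r_k)\le\eps_k$.

The bound $|D\eta_r(x)|\le Cr^{-d-1}e^{-|x|}$ gives
\[
|D_xA|+|D\mu_r|+|Dm|\le Cr^{-d-1}w\le Cr^{-d-2}m .
\]
The bounded functions $A/m$ and $\mu_r/m$ are therefore Lipschitz in $x$, with constant $Cr^{-d-2}$. Consequently,
\[
\omega_b(s)\le\min\big\{2\omega(r_k),\ \omega(s)+Cr_k^{-d-2}s\big\}.
\]
Fix $j_0$ with $2^{j_0}\ge2(d+2)$. For $j\ge k+j_0$ we have $r_k^{-d-2}r_j\le r_j^{1/2}$. Use the first bound in the minimum for $j<k+j_0$, and the second for the other $j$. This gives
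\[
\Omega_0(b)\le C2^{k/2}\omega(r_k)+\sum_{j\ge k+j_0}2^{j/2}\big(\omega(r_j)+Cr_j^{1/2}\big)\le C\eps_k ,
\]
which proves \eqref{eq:b}.

For $\varphi\in\sD$, Fubini's theorem and the identity $A=a\mu_r+bm$ give
\[
\mu\big(\cL(\eta_r*\varphi)\big)=\frac12\iint\Delta_z\varphi(x)\,A(x,z)\,\nu(\mathrm dz)\dd x=\ip{\mu_r}{\cL\varphi}+\ip{\mu_r+rw}{L_b\varphi}.
\]
Thus \eqref{eq:moll} is \eqref{eq:green} for the test function $\eta_r*\varphi$. The functions $\mu_r$, $\pi_r$ and $w$ belong to $L^1\cap L^\infty$, so the identity extends to $H_p^\psi$ by Proposition \ref{prop:bdd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MP}]
{\bf Step 1: a common reduction.} Fix $p\in[2,\infty)$, $\lambda\ge\lambda_0$ and a real $f\in C_c^\infty$ with $|f|\le1$. Constants below may depend on these data, but not on $k$. Let $r=r_k$, and let $b$ be given by Lemma \ref{lem:moll}.

By Theorem \ref{thm:Lp}, Proposition \ref{prop:bdd} and \eqref{eq:b}, the operator $(\lambda-\cL)^{-1}L_b$ has norm at most $C\eps_k$ on the complexification of $H_p^\psi$. Choose a small constant $c\in(0,c_0]$. By the Neumann series,
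\[
u_\zeta=(\lambda-\cL-\zeta L_b)^{-1}f
\]
is holomorphic near the disc $|\zeta|\le\varrho:=c/\eps_k$. Take $k$ so large that $\varrho\ge2$. The same series gives
\begin{equation}\label{eq:uz}
\sup_{|\zeta|\le\varrho}\|u_\zeta\|_{H_p^\psi}\le C,\qquad\|u_1-u_0\|_{H_p^\psi}\le C\eps_k .
\end{equation}
Taking $\varphi=u_1$ in \eqref{eq:moll}, we obtain $\mu(\eta_r*f)=\ip{\pi_r}{u_1}+O(r)$.

Suppose that we can show
\begin{equation}\label{eq:goal}
\ip{\pi_{r_k}}{u_1-u_0}\to0\qquad\text{as }k\to\infty .
\end{equation}
Then
\begin{equation}\label{eq:formula}
\mu(f)=\lim_{k\to\infty}\ip{\eta_{r_k}*\pi}{(\lambda-\cL)^{-1}f}.
\end{equation}
The right side depends on $\PP$ only through $\pi$. By uniqueness of Laplace transforms and right continuity, all solutions of $(\cL,\pi)$ then have the same one-dimensional marginals. If this holds for every $\pi$, the martingale problem is well-posed by \cite[Theorem 4.4.2]{EK}.

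\smallskip
{\bf Step 2: proof of (a).} Take $p=2$ and an arbitrary $\pi$. Consider the holomorphic function
\[
\Phi(\zeta)=\ip{\pi_r}{u_\zeta}.
\]
Since $\|\pi_r\|_2\le\|\eta_r\|_2=Cr_k^{-d/2}$, estimate \eqref{eq:uz} gives $|\Phi|\le\exp(C2^k)$ on the disc $|\zeta|\le\varrho$.

If $\zeta\in[-\varrho,\varrho]$ is real, then $|\zeta b|\le c\le c_0$, so $a+\zeta b\ge0$. Lemma \ref{lem:maxp} gives $\|u_\zeta\|_\infty\le1$. As $\pi_r$ is a probability density, $|\Phi(\zeta)|\le1$. Lemma \ref{lem:bern} now yields
\[
|\ip{\pi_r}{u_1-u_0}|=|\Phi(1)-\Phi(0)|\le C2^k\eps_k .
\]
By hypothesis $\omega(r_j)=o(2^{-3j/2})$, so $\eps_k=o(2^{-k})$. This proves \eqref{eq:goal}.

\smallskip
{\bf Step 3: proof of (b).} Take $p=2$, and suppose first that $\pi$ has a density in $L^2$. Then $\|\pi_r\|_2\le\|\pi\|_2$, so \eqref{eq:goal} follows from \eqref{eq:uz}. Thus the one-dimensional marginals are determined by $\pi$. Formula \eqref{eq:formula} also shows that $\mu$ has a density in $L^2$.

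We show by induction on $n$ that two solutions $\PP,\PP'$ with the same $L^2$ initial density have the same $n$-dimensional marginals. For a strictly positive $g\in C_b$ and $\lambda\ge\lambda_0$, define
\[
\widehat\PP(\,\cdot\,)=\frac1{\mu(g)}\,\E\int_0^\infty e^{-\lambda t}g(X_t)\,\mathbf 1\{X_{t+\bullet}\in\cdot\,\}\dd t ,
\]
and define $\widehat\PP'$ from $\PP'$ in the same way. Both measures solve the martingale problem with initial law $g\mu/\mu(g)$, which has an $L^2$ density. By the induction hypothesis, their $n$-dimensional marginals agree. Inverting the Laplace transform in $t$ shows that the $(n+1)$-dimensional marginals of $\PP$ and $\PP'$ agree. Hence $\PP=\PP'$.

Let $\mathcal M(x)$ be the set of solutions of $(\cL,\delta_x)$. By Lemma \ref{lem:exist}, it is non-empty and compact, and it depends upper semicontinuously on $x$. Let $G$ be a bounded continuous function on path space. By the selection results of \cite[Section 12.1]{SV}, there are Borel maps $x\mapsto\PP_x^\pm\in\mathcal M(x)$ that maximize and minimize the expectation of $G$.

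The mixtures of $\PP_x^+$ and of $\PP_x^-$ against a Gaussian density are solutions with the same $L^2$ initial density, so they coincide. Hence the maximum and the minimum agree for almost every $x$. Letting $G$ run through a countable family that separates probability measures proves (b).

\smallskip
{\bf Step 4: proof of (c).} By Fourier inversion, $Z_t$ has a density bounded by $C(t\wedge1)^{-d/\alpha}$. Therefore
\[
\|P_tg\|_\infty\le C(t\wedge1)^{-d/(\alpha p)}\|g\|_p .
\]
For $p>d/\alpha$, integration against $e^{-t}\mathrm dt$ gives $H_p^\psi\subset L^\infty$. So \eqref{eq:uz} implies \eqref{eq:goal} for every $\pi$. Moreover, \eqref{eq:formula} gives $|\mu(f)|\le C\|f\|_p$ for $f\in C_c^\infty$, uniformly in $\pi$. Thus $\mu$ has a density in $L^{p/(p-1)}$, and \eqref{eq:krylov} follows.

\smallskip
{\bf Step 5: the Feller property.} In cases (a) and (c), uniqueness and Lemma \ref{lem:exist} show that $x\mapsto\PP_x$ is weakly continuous. The family is strong Markov by \cite[Theorem 4.4.2]{EK}. By \eqref{eq:exit}, there are no fixed times of discontinuity, so $x\mapsto\E_xf(X_t)$ is continuous for $f\in C_0$. The same estimate shows that this function vanishes at infinity and converges uniformly to $f$ as $t\to0$.
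\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
In the proof of Theorem \ref{thm:Lp}, the lower bound on $a$ was used only for \eqref{eq:const}. For $p=2$, that estimate follows from \eqref{eq:ell} and Plancherel's theorem. Condition \eqref{eq:ell} is inherited by $1-t+ta$. So Theorem \ref{thm:Lp} holds for $p=2$, and Steps 1 and 3 above are unchanged.

In Step 2, the coefficient $a+\zeta b$ may now take negative values. We use instead the two families
\[
a+\zeta^2b^+\qquad\text{and}\qquad a+b+\zeta^2b^-,
\]
where $b^\pm$ are the positive and negative parts of $b$. By \eqref{eq:b}, both are non-negative for real $\zeta$. They equal $a$ and $a+b$ at $\zeta=0$, and they coincide at $\zeta=1$.

Since $\|b^\pm\|_*\le\|b\|_*$, their resolvents are holomorphic and uniformly bounded for $|\zeta|\le(c/\eps_k)^{1/2}$, when $c$ is small and $k$ is large. Apply Lemmas \ref{lem:maxp} and \ref{lem:bern} to each family, as in Step 2. This gives
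\[
|\ip{\pi_r}{u_1-u_0}|\le C2^k\eps_k^{1/2}.
\]
If $\omega(r)=o(\log^{-5/2}(1/r))$, then $\eps_k=o(4^{-k})$, and \eqref{eq:goal} follows.
\end{proof}

\section{Non-uniqueness below the exponent one half}\label{sec:non}

The construction adapts the majority rule of Bramson--Kalikow \cite{BK} for $g$-measures. The exponent $1/2$ also occurs in that theory, in the uniqueness theorem of Johansson--\"Oberg \cite{JO}. We divide the jump sizes into blocks and let each block impose a small bias on the next coarser one. In a block of $n$ jump sizes, a bias of order $n^{-\theta}$ dominates the fluctuations, which are of order $n^{-1/2}$. A sign can therefore be transmitted from arbitrarily small scales.

\begin{proof}[Proof of Theorem \ref{thm:non}]
{\bf Step 1: the coefficient.} Fix $\theta'\in(\theta,1/2)$ and put $\kappa=\frac3{32}e^{-5}$. Choose an odd integer $Q$ with $Q^{\theta'-\theta}\ge9/\kappa$. For $k\ge1$ and $n\ge0$, let
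\[
e_k(x)=\cos(\pi4^kx),\qquad I_n=\mathbb N\cap(Q^n,Q^{n+1}],\qquad Y_n=\frac1{|I_n|}\sum_{k\in I_n}e_k ,
\]
\[
\alpha_n=\tfrac12Q^{-n\theta},\qquad\beta_n=Q^{-n\theta'},\qquad s_n=\max\big\{-1,\min\{1,Y_{n+1}/\beta_{n+1}\}\big\}.
\]
Define
\[
a(x,\pm4^{-k})=1-\alpha_ns_n(x)e_k(x)\qquad\text{for }k\in I_n,
\]
and put $a(x,z)=1$ for all other $z$. Then $1/2\le a\le3/2$.

For $k\in I_n$, the function $a(\cdot,4^{-k})$ has oscillation at most $Q^{-n\theta}$ and Lipschitz constant at most $\exp(CQ^n)$, where $C=C(Q)$. Let $r\le1/2$. If $\exp(CQ^n)\le r^{-1/2}$, its increments over distance $r$ are at most $r^{1/2}$. Otherwise $Q^{-n\theta}\le C'\log^{-\theta}(1/r)$. Hence $\omega(r)=O(\log^{-\theta}(1/r))$.

Let $a^{N,\pm}$ be obtained from $a$ by replacing the single function $s_N$ with the constant $\pm1$. These coefficients are continuous in $x$ and converge uniformly to $a$ as $N\to\infty$. Let $\PP^{N,\pm}$ be corresponding solutions started at $x$. In the next two steps, $\cL$ and $s_n$ refer to any one of these coefficients, and constants do not depend on $N$ or $n$.

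\smallskip
{\bf Step 2: dynamics of a block.} For $l<k$, the function $e_k$ is $4^{-l}$-periodic. For $l\ge k$,
\[
\Delta_{4^{-l}}e_k=-\gamma_{l-k}e_k,\qquad\gamma_j=2\big(1-\cos(\pi4^{-j})\big).
\]
Here $\gamma_0=4$ and $\gamma_j\le\pi^216^{-j}$, so $\sum_{j\ge1}\gamma_j<1$ and $\gamma:=\sum_{j\ge0}\gamma_j<5$. It follows that
\[
\cL Y_n=-\gamma Y_n+\alpha_ns_nV_n+R_n,\qquad V_n=\frac1{|I_n|}\sum_{k,l\in I_n,\ k\le l}\gamma_{l-k}e_ke_l .
\]
The remainder $R_n$ collects the terms with $l\notin I_n$, and $|R_n|\le|I_n|^{-1}\sum_jj\gamma_j$.

Since $e_{k+1}=1-8e_k^2+8e_k^4$, we have $e_k^2+e_{k+1}^2\ge1/16$. The number $|I_n|$ is even, so
\begin{equation}\label{eq:V}
\frac3{32}\le\frac3{|I_n|}\sum_{k\in I_n}e_k^2\le V_n\le5 .
\end{equation}
The bound $|\nabla_{\pm4^{-l}}e_k|\le\pi4^{k-l}\mathbf 1_{\{l\ge k\}}$ and Young's inequality for sums give $\Gamma(Y_n)\le C/|I_n|$. So the martingale part of $Y_n(X_t)$ has second moment at most $CQ^{-n}$ at time $1$. Variation of constants and Doob's inequality now yield
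\begin{equation}\label{eq:Y}
Y_n(X_t)=e^{-\gamma t}Y_n(x)+\alpha_n\int_0^te^{-\gamma(t-s)}(s_nV_n)(X_s)\dd s+W_n(t),
\end{equation}
where $\E\sup_{t\le1}W_n(t)^2\le CQ^{-n}$.

\smallskip
{\bf Step 3: transmission of the sign.} The $e_k$ are orthogonal on $[0,1]$, so $\int_0^1Y_n^2\dd x\le Q^{-n}$. Also $\sum_nQ^{-n}\beta_n^{-2}<\infty$, because $\theta'<1/2$. By the Borel--Cantelli lemma and periodicity, almost every $x$ satisfies $|Y_n(x)|\le\beta_n$ for all large $n$. Fix such an $x$.

Put $t_n=\beta_n/\alpha_n$, so that $t_n\to0$ and $\kappa t_{n-1}\ge9t_n$. Choose $n_0\ge1$ so large that $t_{n_0-1}\le1/2$ and $|Y_n(x)|\le\beta_n$ for $n\ge n_0$. By Chebyshev's inequality, we may also arrange that the event
\[
\mathcal G_N=\Big\{\sup_{t\le1}|W_n(t)|\le\beta_n\ \text{ for }n_0\le n\le N\Big\}
\]
has probability at least $3/4$ under $\PP^{N,\pm}$, for every $N\ge n_0$.

Work under $\PP^{N,+}$, on the event $\mathcal G_N$. Suppose that $n_0\le n\le N$ and that $s_n(X_t)=1$ for $t\in[t_n,1]$. This is true for $n=N$. For $t\in[t_{n-1},1]$, formulas \eqref{eq:V} and \eqref{eq:Y} give
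\[
Y_n(X_t)\ge\alpha_n\big(\kappa(t-t_n)-5t_n\big)-2\beta_n\ge3\alpha_nt_n-2\beta_n=\beta_n .
\]
Thus $s_{n-1}(X_t)=1$ on $[t_{n-1},1]$. By downward induction, $Y_{n_0}(X_t)\ge\beta_{n_0}$ on $[1/2,1]$. The same argument applies under $\PP^{N,-}$, with all signs reversed.

The functional $J=2\int_{1/2}^1Y_{n_0}(X_t)\dd t$ is continuous on the Skorokhod space. We have shown that
\[
\PP^{N,\pm}(\pm J\ge\beta_{n_0})\ge3/4 .
\]
By Lemma \ref{lem:exist}, subsequences of $\PP^{N,\pm}$ converge to solutions $\PP^\pm$ of the original martingale problem started at $x$. The two events are closed, so $\PP^\pm(\pm J\ge\beta_{n_0})\ge3/4$. They are also disjoint, so $\PP^+\ne\PP^-$.
\end{proof}

\end{document}
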